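\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bE}{\mathbf{E}}
\newcommand{\nn}{\bar n}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}

\title[Distributed MIS and hypergraph matching]{Deterministic distributed algorithms for maximal independent set and hypergraph matching via precomputed sampling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a deterministic LOCAL algorithm which finds a maximal independent set of an $n$-vertex graph of maximum degree $\Delta$ in $O(\log \Delta \log n \,(\log\log n)^4)$ rounds. The best earlier bounds were $O(\log^2 \Delta \log n)$ and $\tilde O(\log^{5/3} n)$. For a hypergraph of rank $r$ and size $m$, this gives a maximal matching in $\tilde O(\log (r\Delta) \log m)$ rounds.

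The same method gives a deterministic $O(r)$-approximation to maximum-weight hypergraph matching in $\tilde O(\log m)$ rounds, for every rank and for polynomially bounded weights. Both results rest on a procedure which, after one preprocessing step, repeatedly imitates a random sample of the vertices in $O(\log\log n)$ rounds. It builds on the universal tables which Brandt, Latypov \& Schneider introduced for graph matching.
\end{abstract}

\maketitle

\section{Introduction}
Let $G=(V,E)$ be a graph with $n$ vertices and maximum degree $\Delta$. A \emph{maximal independent set} (MIS) of $G$ is a set of pairwise non-adjacent vertices to which no vertex can be added. We study deterministic algorithms for this problem in the LOCAL model \cite{linial}, where the vertices exchange messages of any size with their neighbors in synchronous rounds.

MIS is the most general of the classical symmetry-breaking problems, since maximal matching, vertex coloring and edge coloring all reduce to it. It also contains \emph{hypergraph maximal matching} (HMM), which is MIS on a line graph and which serves as a subroutine in many graph algorithms \cite{fgk, ghk, harris}.

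The randomized algorithms for MIS repeatedly mark vertices with probability about $1/\Delta$. The known ways of derandomizing this step, starting with that of Harris \cite{harris} for hypergraphs, take about $\log^2 \Delta$ rounds each time it is used. Our main result cuts the average cost of a step to about $\log \Delta$ rounds.\footnote{We write $\tilde O(x)$ for $x \polylog (x)$.}

\begin{theorem}
\label{main1}
There is a deterministic MIS algorithm running in $O(\log \Delta \log n\, (\log\log n)^4)$ rounds.
\end{theorem}

The method also applies to weighted approximation. Let $\theta(G)$ be the largest size of an independent set contained in a closed neighborhood of $G$.

\begin{theorem}
\label{main2}
Suppose the vertices have integer weights $1 \leq w(v) \leq \poly(n)$, and let $\mathrm{OPT}$ be the maximum weight of an independent set. There is a deterministic $O(\log n\,(\log\log n)^3)$-round algorithm to find an independent set $I$ with
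$$
w(I) \geq \Omega \Bigl( \max \Bigl\{ \frac{\mathrm{OPT}}{\theta(G)}, \frac{w(V)}{\Delta+1} \Bigr\} \Bigr).
$$
\end{theorem}

\subsection{Maximal independent set}
The randomized complexity of MIS is $O(\log n)$ \cite{luby, abi}, and this is tight up to a factor of $\log\log n$ \cite{ks}. Deterministic algorithms need $\Omega(\min \{ \Delta, \log n/\log\log n \})$ rounds \cite{bbhors}.

There are two main approaches to polylogarithmic deterministic algorithms. The first is network decomposition \cite{rg}. The second is the gradual rounding of fractional solutions, which gives $O(\log^2 \Delta \log n)$ rounds \cite{fggkr}. Ghaffari \& Grunau \cite{gg23, gg24} combined the two and reached $\tilde O(\log^{5/3} n)$ rounds. Table~\ref{tab1} lists these bounds, without factors of $\poly(\log\log n)$.

\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|}
\hline
Ref & Randomization & Run-time \\
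\hline \hline
\cite{luby, abi} & W.h.p. & $\log n$ \\ \hline
\cite{bek} & Det & $\Delta + \log^* n$ \\ \hline
\cite{rg} & Det & $\log^7 n$ \\ \hline
\cite{fggkr} & Det & $\log^2 \Delta \log n$ \\ \hline
\cite{gg23} & Det & $\log^2 n$ \\ \hline
\cite{gg24} & Det & $\log^{5/3} n$ \\ \hline \hline
This paper & Det & $\log \Delta \log n$ \\ \hline
\end{tabular}
\vspace{1mm}
\caption{Comparison of MIS algorithms.}
\label{tab1}
\end{table}

Theorem~\ref{main1} improves on these deterministic bounds whenever $\log \Delta$ lies between $(\log\log n)^c$ and $\log^{2/3} n/(\log\log n)^c$, for a suitable constant $c$. Our algorithm halves the maximum degree in each phase of $\tilde O(\log n)$ rounds. This cost per phase is optimal up to $\poly(\log\log n)$ factors. Indeed, for $\Delta = \Theta(\log n)$ there are only $O(\log\log n)$ phases, and the lower bound of \cite{bbhors} applies to their total.

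The natural goal is an $\tilde O(\log n)$-round algorithm for all $\Delta$. We fall short of this, and for very large $\Delta$ the algorithm of \cite{gg24} remains faster than ours. The remark at the end of Section~\ref{mis-sec} explains the obstacle.

\subsection{Hypergraph matching and other applications}
Consider a hypergraph of rank $r$ and maximum degree $\Delta$, with $m$ vertices and edges in total. Its line graph has maximum degree less than $r\Delta$ and has $\theta \leq r$. A round on the line graph can be simulated in $O(1)$ rounds. So our theorems immediately give the following.

\begin{corollary}
\label{cor1}
There are deterministic algorithms for:
\begin{enumerate}
\item HMM, in $O(\log (r\Delta) \log m \,(\log\log m)^4)$ rounds;
\item $O(r)$-approximate maximum-weight hypergraph matching with integer weights at most $\poly(m)$, in $O(\log m\, (\log\log m)^3)$ rounds.
\end{enumerate}
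\end{corollary}

Harris \cite{harris} solved the first problem in $\tilde O((r^2 \log \Delta + r \log^2 \Delta) \log n)$ rounds, and \cite{fggkr} gives $O(\log^2 (r\Delta) \log m)$. For the second problem, \cite{harris} takes $\tilde O(r \log \Delta + \log^2 \Delta + \log^* n)$ rounds, which is faster than ours when $r$ and $\Delta$ are small. As a function of the network size, logarithmic time was obtained recently for unweighted graph matching \cite{logmatch}, and $\tilde O(\log^{6/5} n)$ rounds for weighted graph matching \cite{gg26}.

By the standard reduction \cite{luby, linial}, the bound of Theorem~\ref{main1} also holds for $(\deg+1)$-list-coloring.

\subsection{Overview and outline}
Suppose we could sample each vertex with probability $\polylog(n)/\Delta$. The sample would have polylogarithmic degree, and existing methods could finish the rounding in $\poly(\log\log n)$ rounds. We review these methods in Section~\ref{pair-sec}. So the task is to imitate the sampling.

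A sample fixed in advance is of no use, because earlier steps of the MIS algorithm may delete exactly the sampled vertices. But a good sample has two separate properties. It must be \emph{sparse}, and it must carry \emph{enough weight}. Sparsity survives the deletion of vertices, so it can be arranged in advance. Weight is a linear function of the sample, so it can be obtained at the last moment without any coordination.

To exploit this, we split the graph into cells, each controlled by an \emph{owner}. An owner has a long list of candidate samples for its cell, and it picks the one of largest current weight. The lists are prepared so that \emph{every} combination of choices is sparse, apart from $O(\log n)$ vertices per owner. Such lists exist because a choice has only $O(\log n)$ bits, while each exceptional vertex costs a constant factor in probability. Section~\ref{sample-sec} states this sampling lemma and Section~\ref{proof-sec} proves it.

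The exceptional vertices are negligible only if there are few owners compared to the remaining work. So the owners must be thinned out as the algorithm proceeds. Section~\ref{sample-sec} gives the thinning procedure. In Section~\ref{mis-sec} we schedule it recursively, at an amortized cost of $\poly(\log\log n)$ rounds per step, and prove Theorem~\ref{main1}. Section~\ref{weight-sec} proves Theorem~\ref{main2}.

\subsection{Comparison with related work}
The closest work is the $\tilde O(\log n)$-round maximal matching algorithm of Brandt, Latypov \& Schneider \cite{bls}. We use three of their ideas: a random table which is good for all graphs at once, the banning of a maximal family of disjoint bad selections, and the passage from balls of logarithmic radius to the whole graph.

Their algorithm samples \emph{edges}, while only \emph{vertices} get deleted. The sample is larger than the vertex set, so a union bound can cover all residual graphs. For MIS the sample is a small subset of the vertices, and no such union bound holds. Our contribution is the way around this. We precompute only sparsity, we let the owners choose at run time, and we take the union bound over all sets of owners and all their choices.

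The pipelined hitting-set procedure in Lemma~\ref{hit} and the recursion in Proposition~\ref{rec} follow ideas of Ghaffari \& Grunau \cite{gg23, gg24}. We need them in a different form, and so we give full proofs. The only result from this literature that we use without proof is the rounding lemma of \cite{fggkr}.

\subsection{Notation and conventions}
Logarithms are to base two. We write $N(v)$ and $N[v]$ for the open and closed neighborhoods of $v$. For a function $f$ and a set $A$, we write $f(A) = \sum_{a \in A} f(a)$.

We fix a bound $\nn = \poly(n)$ on the vertex IDs and weights. By increasing it, we may assume that $\nn = 2^L$ and $L = 2^{\lambda}$ for an integer $\lambda$, and that $L$ exceeds any needed constant. Thus $L = \Theta(\log n)$ and $\lambda = \Theta(\log\log n)$. We also set
$$
b = L^{30}, \qquad P = b^2, \qquad \rho_0 = 4 \lambda + 1.
$$
Several statements involve an upper bound, called $\mu$ or $\nu$, on a global sum. These bounds appear only in the analysis, and the algorithms do not need to know them.

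\subsection{The LOCAL model}
Each vertex has a distinct ID in $\{1, \dots, \nn\}$, with which we identify it. It knows $\nn$, an upper bound $\Delta$ on the degrees, and its own input. Local computation is free. A vertex whose output has been decided may continue to relay messages. For a hypergraph, the network is the incidence graph, as in \cite{harris}.

\section{Derandomization via pairwise rounding}
\label{pair-sec}
We begin with the rounding lemma of Faour, Ghaffari, Grunau, Kuhn \& Rozho\v{n} \cite[Lemmas 2.4 and 2.5]{fggkr}, in the form stated in \cite[Lemma 2.2]{gg26}.

\begin{lemma}[\cite{fggkr}]
\label{fg}
Consider independent random variables with finite ranges, whose positive probabilities are all at least $\pi \in (0,\tfrac12]$. Suppose they are the nodes of a graph $H$ with a given proper $\zeta$-coloring. Let $U$ and $C$ be sums of non-negative terms, each of which depends on one variable or on two adjacent variables and is known to them. Suppose $\bE[U] \geq 2\bE[C]$. Then, in $O(\log^2 \tfrac1\pi + \log \tfrac1\pi \log^* \zeta)$ rounds on $H$, we can deterministically give each variable a value of positive probability so that $U - C \geq 0.9 (\bE[U] - \bE[C])$.
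\end{lemma}

We only use this when the probabilities are not too small. The following version is convenient.

\begin{lemma}
\label{pair}
Suppose each vertex of $G$ holds at most $L^3$ independent $\{0,1\}$-valued variables. Each is constant or takes both values with probability at least $L^{-61}$. Let $U$ and $C$ be sums of locally known non-negative terms, each involving at most two variables at distance at most $\rho \geq 1$. Then in $O(\rho \lambda^2)$ rounds we can fix the variables so that
$$
U - C \geq 0.9\, \bE[U] - 1.1\, \bE[C].
$$
\end{lemma}
\begin{proof}
For each term of $C$, add to $U$ a constant term equal to twice its expectation. The new sum $U' = U + 2\bE[C]$ satisfies $\bE[U'] \geq 2 \bE[C]$. Apply Lemma~\ref{fg} to $U'$ and $C$, with the coloring given by the IDs. We get $U + 2 \bE[C] - C \geq 0.9(\bE[U] + \bE[C])$.
\end{proof}

Much smaller probabilities can also be handled quickly, if we accept a large loss in cost. The proof of the next result is deferred to Appendix~\ref{hit-app}.

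\begin{lemma}
\label{hit}
Let $1 \leq k, F \leq 2L$ be integers. Suppose each vertex holds at most $L+1$ \emph{elements} and any number of \emph{constraints}. An element $o$ has a cost $\kappa(o) \geq 0$ and a value $z(o) \geq b^{-k}$. A constraint $t$ has a weight $\omega(t) \geq 0$ and a set $\Gamma_t$ of elements within distance $\rho \geq 1$, with $z(\Gamma_t) \geq 1$. Suppose that $\sum_o \kappa(o) z(o) \leq \mu$ and $\sum_t \omega(t) \leq \mu$.

Then in $O((k+F) \rho \lambda^2)$ rounds we can find a set $O'$ of elements with $\kappa(O') \leq b^{k/10} \mu$, such that the constraints with $\Gamma_t \cap O' = \emptyset$ have total weight at most $2^{-F} \mu$.
\end{lemma}

\section{Derandomization via precomputed sampling}
\label{sample-sec}

\subsection{The sampling lemma}
Vertices of different weights need owners of different densities, so each owner carries a class.

\begin{definition}[Owners]
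An \emph{owner} is a pair $(v,j)$ with $v \in V$ and $j \in \{0, \dots, L\}$. It is located at $v$, and it has \emph{class} $j$ and \emph{cost} $2^j$. For a set $O$ of owners, $\cost(O)$ is the sum of their costs. We say that $O$ \emph{serves} a pair $(u,j)$ \emph{at radius} $\rho$ if $O$ contains some $(v,j)$ with $\dist(u,v) \leq \rho$.
\end{definition}

\begin{definition}[Instances and tests]
An \emph{instance} consists of a graph $G$ on a subset of $\{1, \dots, \nn\}$, together with a probability $p(u) \in \{1, \tfrac12, \tfrac14, \dots, \nn^{-2} \}$ and a color in $\{0, \dots, L\}$ for each vertex $u$. A \emph{test} is specified by a vertex $v$, called its \emph{center}, and a color. It is the set of neighbors of $v$ with that color.
\end{definition}

Here is our main technical result.

\begin{lemma}
\label{sample}
An instance can be preprocessed in $O(L \lambda)$ rounds so that any number of queries of the following kind can be answered, in $O(\lambda)$ rounds each.

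A query consists of weights $w: V \rightarrow \{0\} \cup [1, \nn]$ and a set $O$ of owners which serves $(u, \lfloor \log w(u) \rfloor)$ at radius $\rho_0$ whenever $w(u) > 0$. The answer is a set $S$ of vertices of positive weight with the following properties:
\begin{enumerate}
\item[(S1)] $w(S) \geq \tfrac12 \sum_u p(u) w(u)$.
\item[(S2)] There is a set $B \subseteq S$ with $w(B) \leq 192 L \cost(O)$, such that every test $T$ satisfies
$$
|T \cap (S - B)| \leq 6 p(T) + 12 L^2.
$$
\end{enumerate}
\end{lemma}

Note that $w$ and $O$ may depend arbitrarily on the preprocessing and on earlier answers. The set $B$ is not computed. We prove the lemma in Section~\ref{proof-sec}.

\subsection{Thinning the owners}
Property (S2) is useful only if $\cost(O)$ is small. The next lemma reduces the cost toward that of a given fractional solution, with a small increase in the radius.

\begin{lemma}
\label{thin}
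Let $1 \leq k, F \leq 2L$ be integers and let $\rho \leq 4 \lambda$. Suppose we are given a set $\cD$ of pairs $(u,j)$, called \emph{demands}, with weights $\omega \geq 0$, a \emph{mass} $f(v,j) \geq 0$ for each pair, and a set $O$ of owners, such that:
\begin{enumerate}
\item[(T1)] $O$ serves every demand at radius $\rho$.
\item[(T2)] Every demand $(u,j)$ has $\sum_{v: \dist(u,v) \leq 2} f(v,j) \geq 1$.
\item[(T3)] $\omega(\cD) \leq \mu$, \ $\sum_{v,j} 2^j f(v,j) \leq \mu$, \ and $\cost(O) \leq b^k \mu$.
\end{enumerate}
Then in $O((k+F) \lambda^3)$ rounds we can find $O' \subseteq O$ with $\cost(O') \leq 2 b^{k/10} \mu$, which serves at radius $\rho + 4$ all the demands except for some of total weight at most $2^{1-F} \mu$.
\end{lemma}
\begin{proof}
Each pair $(v,j)$ sends its mass to an arbitrary class-$j$ owner of $O$ within distance $\rho+2$, if there is one. For $o \in O$, let $z(o)$ be $b^{-k}$ plus the mass it receives, and let $\kappa(o)$ be its cost. By (T3) we have $\sum_o \kappa(o) z(o) \leq 2 \mu$.

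For a demand $t = (u,j)$, let $\Gamma_t$ be the set of class-$j$ owners of $O$ within distance $\rho + 4$ of $u$. By (T1), all class-$j$ mass within distance $2$ of $u$ gets sent, and it lands in $\Gamma_t$. So $z(\Gamma_t) \geq 1$ by (T2). Now apply Lemma~\ref{hit} with $2\mu$ in place of $\mu$.
\end{proof}

\section{Proof of Lemma~\ref{sample}}
\label{proof-sec}
There are at most $\nn^2$ possible owners. Each of them has $\nn^7$ \emph{entries} $(o, \sigma)$, for $\sigma = 1, \dots, \nn^7$. A \emph{table} $R$ assigns a number $R(o, \sigma, u) \in \{1, \dots, \nn^2\}$ to each entry $(o,\sigma)$ and each possible vertex $u$. We say that the entry \emph{samples} $u$ if $R(o, \sigma, u) \leq p(u) \nn^2$.

Order the owners by class, breaking ties by location. For a set $Q$ of owners, the \emph{$Q$-owner} of a vertex $u$ is the largest member of $Q$ within distance $\rho_0$ of $u$, if there is one. Let $V_j(Q)$ be the set of vertices whose $Q$-owner has class $j$. For a test $T$, define the threshold
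$$
t_j(Q,T) = \bigl \lceil 6 \max \{ p(T \cap V_j(Q)), L \} \bigr \rceil.
$$
The following objects record a failure of sparsity which is large compared to the number of owners involved.

\begin{definition}[Witness]
A \emph{witness} for an instance consists of a non-empty set $Q$ of owners, one entry for each of them, a class $j$, a sequence of tests $T_1, \dots, T_q$ (with repetitions allowed), and pairwise disjoint sets $B_i \subseteq T_i \cap V_j(Q)$ such that
$$
|B_i| = t_j(Q,T_i) \quad \text{for all $i$}, \qquad \text{and} \qquad \sum_i |B_i| \geq 24 L |Q|.
$$
The witness \emph{occurs} if every vertex of $\bigcup_i B_i$ is sampled by the entry of its $Q$-owner. Two witnesses are \emph{disjoint} if they have no entry in common.
\end{definition}

\begin{proposition}
\label{table}
There is a table with the following properties:
\begin{enumerate}
\item[(a)] No instance has $\nn^3$ pairwise disjoint occurring witnesses.
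\item[(b)] For all $o$ and $u$, each value in $\{1, \dots, \nn^2 \}$ equals $R(o,\sigma,u)$ for at least $\tfrac34 \nn^5$ choices of $\sigma$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose all the numbers independently and uniformly. Then an entry samples $u$ with probability exactly $p(u)$. By the Chernoff bound, (b) fails with probability at most $\nn^5 e^{-\nn^5/32} \leq \tfrac14$.

For (a), fix an instance. We first bound the expected number of occurring witnesses with given $Q$, given entries and given $j$. For a test $T$, write $t(T) = t_j(Q,T)$. With $t = t(T)$, the sum of $\prod_{u \in A} p(u)$ over all $t$-element sets $A \subseteq T \cap V_j(Q)$ is at most
$$
\frac{p(T \cap V_j(Q))^t}{t!} \leq (e/6)^t \leq 2^{-t}.
$$
The sets $B_i$ are disjoint, so they depend on independent table values. There are at most $\nn^2$ tests, and each has $2^{-t(T)/2} \leq \nn^{-3}$. Hence the expected number is at most
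$$
\sum_{q \geq 1} \ \sum_{\substack{T_1, \dots, T_q \\ \sum_i t(T_i) \geq 24 L |Q|}} \prod_{i} 2^{-t(T_i)}
\ \leq \ 2^{-12 L |Q|} \sum_{q \geq 1} \Bigl( \sum_T 2^{-t(T)/2} \Bigr)^q \ \leq \ \nn^{-12 |Q|}.
$$
For $|Q| = s$, there are at most $\nn^{9s+1} \leq \nn^{10 s}$ choices for $Q$, its entries and $j$. So the expected number of all occurring witnesses is at most $\sum_{s \geq 1} \nn^{-2s} \leq \tfrac12$.

Pairwise disjoint witnesses occur independently. So the probability that $\nn^3$ pairwise disjoint witnesses occur is at most $2^{-\nn^3}$. There are at most $2^{2 \nn^2}$ instances. By a union bound, (a) fails with probability at most $\tfrac14$.
\end{proof}

Every vertex computes the lexicographically first such table, which depends only on $\nn$.

\smallskip \noindent \textbf{Preprocessing.} Let $\rho_1 = (2 \rho_0 + 2) L + \rho_0 + 1$. A witness is \emph{near} a vertex $c$ if all its owners and all the centers of its tests are within distance $\rho_1$ of $c$. Each vertex $c$ learns the instance up to distance $\rho_1 + \rho_0 + 1$, which determines the witnesses near $c$. It picks a maximal family of pairwise disjoint occurring witnesses near $c$, and \emph{bans} all their entries. It then informs the owners concerned. This takes $O(L \lambda)$ rounds.

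An entry is \emph{permitted} if no vertex bans it. By Proposition~\ref{table}(a), each owner has at most $\nn \cdot \nn^3$ banned entries. By maximality, an occurring witness which is near some vertex must contain a banned entry.

\smallskip \noindent \textbf{Answering a query.} The \emph{cell} of $o \in O$ is the set of vertices of positive weight whose $O$-owner is $o$. Every vertex of positive weight lies in some cell. Each $o \in O$ chooses a permitted entry which maximizes the weight of the vertices it samples in its cell. Let $S$ be the set of all vertices sampled in this way. This takes $O(\rho_0) = O(\lambda)$ rounds.

\begin{proposition}
The set $S$ satisfies (S1).
\end{proposition}
\begin{proof}
By Proposition~\ref{table}(b), the number of permitted entries of $o$ which sample a vertex $u$ is at least $\tfrac34 p(u) \nn^7 - \nn^4 \geq \tfrac12 p(u) \nn^7$. So a uniformly random permitted entry samples $u$ with probability at least $p(u)/2$. The chosen entry does at least as well as the average. Now sum over the cells.
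\end{proof}

\begin{proposition}
The set $S$ satisfies (S2).
\end{proposition}
\begin{proof}
Fix a class $j$, and let $O_{\geq j}$ be the set of owners in $O$ of class at least $j$. As long as some test $T$ contains $t_j(O,T)$ unremoved vertices of $S \cap V_j(O)$, remove a set of exactly that many. This produces tests $T_i$ and disjoint sets $B_i$. Let $B^{(j)}$ be their union. We claim that
\begin{equation}
\label{bj}
|B^{(j)}| \leq 48 L |O_{\geq j}|.
\end{equation}

We use a standard ball-carving argument. For each $i$, place $|B_i|$ tokens on the center of $T_i$. There are at most $\nn = 2^L$ tokens. Let $a = 2 \rho_0 + 2$. While tokens remain, pick a vertex $c$ which holds one. Let $s$ be the least multiple of $a$ such that the ball of radius $s + a$ around $c$ holds at most twice as many remaining tokens as the ball of radius $s$. Then $s \leq aL$. Record the set $X$ of vertices within distance $s$ of $c$ which still hold tokens, and delete all tokens within distance $s+a$ of $c$. The recorded sets are at distance more than $a$ from each other, and together they account for at least half of the tokens.

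For a recorded set $X$, let $Q_X$ be the set of owners in $O_{\geq j}$ within distance $\rho_0 + 1$ of $X$. The sets $Q_X$ are non-empty and pairwise disjoint. Let $T$ be a test centered in $X$. Then $Q_X$ contains every owner of $O_{\geq j}$ within distance $\rho_0$ of a vertex of $T$. So $T \cap V_j(Q_X) = T \cap V_j(O)$, and these vertices have the same owners under $Q_X$ as under $O$.

Suppose $X$ held at least $24 L |Q_X|$ tokens. Then $Q_X$, its chosen entries, and the pairs $(T_i, B_i)$ centered in $X$ would form an occurring witness near $c$. All of its entries would be permitted, which is impossible. Summing over the sets $X$ gives Eq.~(\ref{bj}).

Now let $B = \bigcup_j B^{(j)}$. A vertex $u \in S \cap V_j(O)$ has $w(u) < 2^{j+1}$, since an owner of class $\lfloor \log w(u) \rfloor$ lies within distance $\rho_0$ of it. So
$$
w(B) \leq \sum_j 2^{j+1} \cdot 48 L |O_{\geq j}| \leq 192 L \cost(O).
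$$
Finally, when the removal stops, every test $T$ has at most $6 p(T \cap V_j(O)) + 6L$ vertices in $(S - B) \cap V_j(O)$. Summing over the $L+1$ classes gives the bound in (S2).
\end{proof}

This completes the proof of Lemma~\ref{sample}.

\section{Maximal independent set}
\label{mis-sec}
We show the following result, which describes one phase of the algorithm.

\begin{theorem}
\label{phase}
Suppose $G$ has maximum degree at most $\Delta$, where $\Delta \leq \nn$ is a power of two. There is a deterministic $O(L \lambda^4)$-round algorithm to find an independent set $I$ such that deleting $I$ and its neighbors leaves a graph of maximum degree at most $\Delta/2$.
\end{theorem}

We build $I$ gradually, starting from the empty set. A vertex is \emph{live} if it is neither in $I$ nor adjacent to $I$. It is \emph{heavy} if it is live and has more than $\Delta/2$ live neighbors. The set of heavy vertices can only shrink, and our goal is to make it empty. Neighborhoods and distances always refer to $G$ itself.

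If $\Delta > P$, we start by running the preprocessing of Lemma~\ref{sample}, with a single color and with $p(u) = P/\Delta$ for all $u$. For a vertex set $W$, define the set of demands
$$
\cD(W) = \bigl \{ (v,j) \ : \ v \in W, \text{ and some $u \in N(v)$ has } |N(u) \cap W| \geq 2^j \bigr \}.
$$
Note that $\cD(W') \subseteq \cD(W)$ for $W' \subseteq W$.

We first show how to carry out one step of Luby's algorithm, given a cheap set of owners.

\begin{proposition}
\label{step}
Let $W$ be a set of heavy vertices. Suppose $O$ serves $\cD(W)$ at radius $4 \lambda$ and $\cost(O) \leq b \nu$. Then in $O(\lambda^2)$ rounds we can find an independent set of live vertices which is adjacent to at least $|W|/500 - \nu/8000$ vertices of $W$.
\end{proposition}
\begin{proof}
Let $w(u) = |N(u) \cap W|$ if $u$ is live, and $w(u) = 0$ otherwise. Since the vertices of $W$ are heavy, $w(V) \geq \Delta |W|/2$. If $w(u) > 0$, then any neighbor $v \in W$ of $u$ has the demand $(v, \lfloor \log w(u) \rfloor)$. So $w$ and $O$ form a valid query.

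Let $d = \min \{ \Delta, P \}$ and $D = 7d$. If $\Delta > P$, let $S$ and $B$ be as in Lemma~\ref{sample}. Otherwise, let $S$ be the set of all vertices of positive weight and let $B = \emptyset$. In both cases we have
\begin{equation}
\label{three}
w(S) \geq \frac{d |W|}{4}, \qquad \frac{w(B)}{50 d} \leq \frac{\nu}{8000}, \qquad |N(v) \cap (S - B)| \leq D \ \text{ for all $v \in V$}.
\end{equation}

Order the vertices by $w$, breaking ties by ID. Let $S'$ be the set of vertices in $S$ with at most $2D$ larger neighbors in $S$. A vertex $u \in S - S'$ has more than $D$ larger neighbors in $B$, and so $w(u) \leq w(N(u) \cap B)/D$. Each vertex of $B$ has at most $D$ neighbors in $S - B$. Summing over $u \in S - S' - B$ gives $w(S - S' - B) \leq w(B)$.

For each $v \in W$, choose a subset $A_v \subseteq N(v) \cap S'$ of size $\min \{ D, |N(v) \cap S'| \}$, and let $\Sigma = \sum_{v \in W} |A_v|$. By Eq.~(\ref{three}), we have $|A_v| \geq |N(v) \cap (S' - B)|$. Hence
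$$
\Sigma \geq w(S' - B) \geq w(S) - 2 w(B).
$$

Now mark each vertex of $S'$ independently with probability $q = 1/(10D)$, and let $X_u$ be the indicator that $u$ is marked. Let $N^+(u)$ be the set of larger neighbors of $u$ in $S'$. We \emph{select} each marked vertex $u$ for which no vertex of $N^+(u)$ is marked. The selected vertices are live and independent. Define
$$
U_v = \sum_{u \in A_v} X_u, \qquad C_v = \sum_{\{u,u'\} \subseteq A_v} X_u X_{u'} + \sum_{u \in A_v} \sum_{y \in N^+(u)} X_u X_y,
$$
where the first sum in $C_v$ is over pairs of distinct vertices. We always have $U_v - C_v \leq U_v - \binom{U_v}{2} \leq 1$. If no vertex of $A_v$ is selected, then the last sum is at least $U_v$, so $U_v - C_v \leq 0$. Thus, with $U = \sum_v U_v$ and $C = \sum_v C_v$, at least $U - C$ vertices of $W$ have a selected neighbor.

We have $\bE[U] = q \Sigma$ and $\bE[C] \leq q^2 \Sigma (D/2 + 2D) = q \Sigma/4$. Since $q \geq L^{-61}$, Lemma~\ref{pair} finds a marking in $O(\lambda^2)$ rounds with
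\[
U - C \geq 0.6\, q \Sigma \geq \frac{0.06}{7d} \Bigl( \frac{d |W|}{4} - 2 w(B) \Bigr) \geq \frac{|W|}{500} - \frac{\nu}{8000}. \qedhere
\]
\end{proof}

We cannot afford to compute a cheap set of owners from scratch for each step. Instead, we keep sets of owners at $\lambda$ different scales. A more expensive set takes longer to thin out, but this is needed less often. Let $g_h = 2^h + 2$.

\begin{proposition}
\label{rec}
Let $0 \leq h \leq \lambda$. Suppose $|W| \leq \nu$, and $O$ serves $\cD(W)$ at radius $4(\lambda - h)$, and $\cost(O) \leq b^{2^h} \nu$. Then in $O(2^h \lambda^4)$ rounds we can extend $I$ so that at most $2^{-g_h} \nu$ vertices of $W$ remain heavy.
\end{proposition}
\begin{proof}
For $h = 0$, apply Proposition~\ref{step} to the currently heavy vertices of $W$, add the result to $I$, and repeat $2100$ times. While the number of these vertices is at least $\nu/8$, each step multiplies it by at most $0.999$. Since $0.999^{2100} < 1/8 = 2^{-g_0}$, this suffices.

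For $h \geq 1$, we run the following procedure twice. In the analysis, we let $\nu' = \nu$ the first time and $\nu' = 2^{1 - g_{h-1}} \nu$ the second time.

Let $W'$ be the set of heavy vertices in $W$, and suppose that $|W'| \leq \nu'$. Apply Lemma~\ref{thin} to $O$ and the demands $\cD(W')$, each of weight one. Use the masses $f(v,j) = 2^{-j}$ for $v \in W'$ and $f(v,j) = 0$ otherwise, and the parameters
$$
k = 2^{h+1}, \qquad F = g_{h-1} + \lambda + 2, \qquad \mu = 2 L \nu'.
$$
Condition (T1) holds since $W' \subseteq W$, and (T2) holds by the definition of $\cD(W')$. For (T3), the first two sums are at most $(L+1) |W'| \leq \mu$, and $\cost(O) \leq b^{2^h} 2^{g_{h-1}} \nu' \leq b^k \mu$. We obtain a set $O'$ with
$$
\cost(O') \leq 4 L\, b^{0.4 \cdot 2^{h-1}} \nu' \leq b^{2^{h-1}} \nu'.
$$
At radius $4(\lambda - h + 1)$, it serves all but $2^{1-F} \mu = 2^{-g_{h-1}} \nu'$ of the demands.

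Let $W''$ be the set of vertices in $W'$ whose demands are all served. Then $W''$, $O'$ and $\nu'$ satisfy the hypotheses for $h-1$, and we recurse on them. Afterwards, the number of heavy vertices in $W$ is at most
$$
|W' - W''| + 2^{-g_{h-1}} \nu' \leq 2^{1 - g_{h-1}} \nu'.
$$
This justifies the assumption $|W'| \leq \nu'$ in the second run. After that run, at most $2^{2 - 2 g_{h-1}} \nu = 2^{-g_h} \nu$ heavy vertices remain in $W$.

The run-time satisfies $\tau_0 = O(\lambda^2)$ and $\tau_h = 2 \tau_{h-1} + O((2^h + \lambda) \lambda^3)$. Since $h \leq \lambda$, this gives $\tau_h = O(2^h \lambda^4)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{phase}]
Let $W$ be the initial set of heavy vertices, let $\nu = |W|$, and let $O = W \times \{0, \dots, L \}$. Then $O$ serves $\cD(W)$ at radius zero, and $\cost(O) \leq 2 \nn \nu \leq b^L \nu$. Apply Proposition~\ref{rec} with $h = \lambda$. It leaves at most $2^{-L-2} |W| < 1$ heavy vertices. Together with the preprocessing, this takes $O(L \lambda^4)$ rounds.
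\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
Round $\Delta$ up to a power of two. Apply Theorem~\ref{phase} with the degree bounds $\Delta, \Delta/2, \dots, 1$, each time to the graph left by the previous phase. The remaining vertices are then isolated. Together with the independent sets of all the phases, they form an MIS.
\end{proof}

\noindent \textbf{Remark.} The bound in (S2) refers to the degrees at the time of preprocessing. Once the degrees have dropped by more than a polylogarithmic factor, it is too weak for Proposition~\ref{step}, and we must preprocess again. This is the source of the factor $\log \Delta$, and we do not know how to avoid it.

\section{Maximum-weight independent sets and matchings}
\label{weight-sec}
To prove Theorem~\ref{main2}, we find a fractional solution and round it with a single query. Following \cite{fggkr}, we charge a conflict the weight of its lighter endpoint. For $x: V \rightarrow [0,1]$, define the \emph{load} of $u$ by
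$$
\ell(u) = \sum_{v \in N[u]} x(v) \min \{ 1, w(v)/w(u) \}.
$$
The usual doubling procedure gives a suitable fractional solution.

\begin{proposition}
\label{frac}
In $O(L)$ rounds we can find powers of two $x(u) \in [2^{-L-2}, \tfrac12]$ such that, with $Z = \sum_u x(u) w(u)$:
\begin{enumerate}
\item[(a)] Every vertex has $\ell(u) \geq \tfrac12$.
\item[(b)] The vertices with $\ell(u) \leq 6$ contribute at least $Z/2$ to $Z$.
\item[(c)] $\mathrm{OPT} \leq 2 \theta(G) Z$ and $w(V) \leq 2 (\Delta+1) Z$.
\end{enumerate}
\end{proposition}
\begin{proof}
Start with $x(u) = 2^{-L-2}$, so that all loads are at most $\tfrac14$. In each round, an unfrozen vertex freezes if its load is at least $\tfrac12$, and doubles its value otherwise. All vertices freeze within $L+2$ rounds. Loads never decrease, so (a) holds.

When a vertex freezes, its load is less than one. Charging each edge to an endpoint which freezes last, we get
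$$
\sum_{uv \in E} x(u) x(v) \min \{ w(u), w(v) \} \leq Z.
$$
So the final loads satisfy $\sum_u x(u) w(u) \ell(u) \leq 3Z$, and (b) follows from Markov's inequality.

By (a), we have $w(u) \leq 2 \sum_{v \in N[u]} x(v) w(v)$. Summing over an independent set, or over all of $V$, gives (c).
\end{proof}

\begin{proposition}
\label{own}
In $O(L \lambda^3)$ further rounds we can find a set $V'$ of vertices with $\ell(u) \leq 6$, and a set $O$ of owners which serves $(u, \lfloor \log w(u) \rfloor)$ at radius $4 \lambda$ for all $u \in V'$, such that
$$
\sum_{u \in V'} x(u) w(u) \geq Z/4, \qquad \cost(O) \leq 4 L b Z.
$$
\end{proposition}
\begin{proof}
Give each vertex $u$ the demand $(u, \lfloor \log w(u) \rfloor)$, with weight $x(u) w(u)$. Define the masses $f(v,j) = 2 x(v) \min \{ 1, w(v)/2^j \}$ and let $\mu = 4 L Z$. Then (T2) holds by Proposition~\ref{frac}(a). The demands have total weight $Z \leq \mu$, and $\sum_{v,j} 2^j f(v,j) \leq 2 (L+1) Z \leq \mu$.

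Initially let $O$ be the set of demands itself. It serves them at radius zero and has cost at most $w(V) \leq 2 \nn Z \leq b^L \mu$. For $h = \lambda, \dots, 1$, apply Lemma~\ref{thin} with $k = 2^h$ and $F = 2 \lambda + 5$, and discard the demands which are no longer served. Each application reduces the bound on the cost from $b^{2^h} \mu$ to $b^{2^{h-1}} \mu$, adds $4$ to the radius, and discards weight at most $Z/(4L)$.

In the end we have $\cost(O) \leq b \mu$, and we have discarded weight at most $Z/4$. Let $V'$ be the set of vertices with $\ell(u) \leq 6$ whose demand remains, and use Proposition~\ref{frac}(b). The run-time is $\sum_h O((2^h + \lambda) \lambda^3) = O(L \lambda^3)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Compute $x$, $V'$ and $O$ as above. Preprocess the instance with $p(u) = \min \{ 1, P x(u) \}$, in which $u$ has color $\lfloor \log w(u) \rfloor$. Let $V''$ be the set of $u \in V'$ with $x(u) < 1/P$. Make one query with the owners $O$, with weights $w$ on $V''$ and zero elsewhere, and let $S$ and $B$ be as in Lemma~\ref{sample}. Define
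$$
y(u) = \begin{cases} 1/P & \text{if $u \in S$,} \\ x(u) & \text{if $u \in V' - V''$,} \\ 0 & \text{otherwise.} \end{cases}
$$
By (S1), we have $\sum_u y(u) w(u) \geq Z/8$.

For a vertex set $A$, let $\ell_A(u) = \sum_{v \in N(u) \cap A} y(v) \min \{ 1, w(v)/w(u) \}$. Let $u \in V'$, and let $T_i$ be the test with center $u$ and color $i$. By (S2),
\begin{equation}
\label{eighty}
\ell_{V-B}(u) \leq \ell(u) + \frac{1}{P} \sum_{i=0}^L \min \Bigl \{ 1, \frac{2^{i+1}}{w(u)} \Bigr \} \bigl( 6 P x(T_i) + 12 L^2 \bigr) \leq 13 \ell(u) + 1 \leq 80.
\end{equation}

Let $A$ be the set of vertices with $y(u) > 0$ and $\ell_V(u) \leq 160$. Any other vertex with $y(u) > 0$ has $\ell_B(u) > 80$. By symmetry, and by Eq.~(\ref{eighty}) applied to the vertices of $B$,
$$
\sum_{u \notin A \cup B} y(u) w(u) \leq \frac{1}{80} \sum_{u \notin B} y(u) w(u) \ell_B(u) = \frac{1}{80} \sum_{v \in B} y(v) w(v) \ell_{V-B}(v) \leq \frac{w(B)}{P}.
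$$
Since $w(B) \leq 768 L^2 b Z$ and $P = b^2$, we get $\sum_{u \in A} y(u) w(u) \geq Z/8 - 2 w(B)/P \geq Z/9$.

Finally, mark each $u \in A$ independently with probability $y(u)/400 \geq L^{-61}$. Let $U$ be the weight of the marked vertices, and let $C$ be the sum of $\min \{ w(u), w(v) \}$ over the edges $uv$ with both ends marked. Then $\bE[U] \geq Z/3600$, and $\bE[C] \leq \tfrac12 \cdot \tfrac{160}{400} \bE[U] = \bE[U]/5$. Lemma~\ref{pair} finds a marking with $U - C \geq Z/6000$. Unmarking the lighter end of every such edge, with ties broken by ID, leaves an independent set of weight at least $U - C$. The theorem now follows from Proposition~\ref{frac}(c).
\end{proof}

\appendix

\section{Proof of Lemma~\ref{hit}}
\label{hit-app}
We round the values in $k$ stages, each by a factor of $b$. All the stages run at the same time, and a constraint moves on as soon as its current stage succeeds for it.

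We maintain vectors $z_0, \dots, z_k$ on the elements, and a \emph{level} $i(t) \in \{0, \dots, k\}$ for each constraint. They satisfy two invariants: the non-zero values of $z_i$ are at least $b^{i-k}$, and $z_{i(t)}(\Gamma_t) \geq 1$ for all $t$. Initially $z_0 = z$, the other vectors are zero, and all levels are zero. For a vector $y$, write $\kappa \cdot y = \sum_o \kappa(o) y(o)$. Define
$$
\phi_t = \omega(t) 2^{k - i(t)}, \qquad \Phi = \sum_{t : i(t) < k} \phi_t, \qquad s^* = 14 (k + F), \qquad \alpha = 80 k s^*.
$$
Since $k, F \leq 2L$, we have $\alpha \leq L^3 = b^{1/10}$. We perform $s^*$ steps, and show by induction that after $s$ steps
\begin{equation}
\label{inv}
\Phi \leq \bar \Phi_s := 2^k (0.95)^s \mu, \qquad \kappa \cdot z_i \leq \frac{s}{s^*} \alpha^i \mu \quad \text{for $i = 1, \dots, k$}.
\end{equation}
This holds for $s = 0$. The vector $z_0$ never changes, so $\kappa \cdot z_0 \leq \mu$ throughout.

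Suppose that $s < s^*$ steps have been done. For each $i < k$ and each element with $z_i(o) > 0$, let $q = z_i(o)/b^{i+1-k}$ if this is at most $\tfrac12$, and let $q = 1$ otherwise. Note that $q \geq 1/b$. Independently for each such pair, set $y_i(o) = z_i(o)/q$ with probability $q$. All other values $y_i(o)$ are zero. Then $y_i(o)$ has mean $z_i(o)$ and variance at most $z_i(o)$, and its non-zero value is at least $b^{i+1-k}/2$.

For a constraint $t$ at level $i < k$, let $Y_t = y_i(\Gamma_t)/z_i(\Gamma_t)$. Then $\bE[Y_t] = 1$ and $\bE[Y_t^2] \leq 2$. With sums over the constraints at levels below $k$, define
$$
U = \sum_t \phi_t Y_t, \qquad C_1 = \sum_t \phi_t Y_t^2/4, \qquad C_2 = \sum_{i < k} \frac{2^k (0.95)^s}{10 k \alpha^i} \, \kappa \cdot y_i.
$$
We have $\bE[U] = \Phi$, $\bE[C_1] \leq \Phi/2$ and $\bE[C_2] \leq \bar \Phi_s/10$. These sums expand into non-negative terms, each with at most two variables at distance at most $2\rho$. So Lemma~\ref{pair} fixes the vectors $y_i$ in $O(\rho \lambda^2)$ rounds with
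\begin{equation}
\label{gain}
U - C_1 - C_2 \geq 0.35\, \Phi - 0.11\, \bar \Phi_s.
\end{equation}
We now add $8 y_i$ to $z_{i+1}$ for all $i < k$, and we raise by one the level of each constraint with $Y_t \geq 1/8$. This preserves the two invariants.

Since $Y - Y^2/4 \leq 1$ for all $Y$, we have $U - C_1 \leq \Phi$. So Eq.~(\ref{gain}) gives $C_2 \leq \bar \Phi_s$. It follows that $\kappa \cdot 8 y_i \leq 80 k \alpha^i \mu = \alpha^{i+1} \mu/s^*$, which proves the second part of Eq.~(\ref{inv}).

Let $\Phi^+$ be the sum of the old values $\phi_t$ over the constraints which were raised. Then $U - C_1 \leq \Phi^+ + \Phi/8$, so Eq.~(\ref{gain}) gives $\Phi^+ \geq 0.225\, \Phi - 0.11\, \bar \Phi_s$. The new potential is at most
$$
\Phi - \Phi^+/2 \leq 0.8875\, \Phi + 0.055\, \bar \Phi_s \leq \bar \Phi_{s+1}.
$$
This proves the first part of Eq.~(\ref{inv}).

After $s^*$ steps, we return the support $O'$ of $z_k$. The non-zero values of $z_k$ are at least one, so $\kappa(O') \leq \alpha^k \mu \leq b^{k/10} \mu$. Every constraint at level $k$ meets $O'$. Since $0.95^{14} < \tfrac12$, the other constraints have total weight at most $\Phi \leq 2^{-F} \mu$. \qed

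\end{document}
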